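\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Notation}{Notation}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\begin{center}
{\bf\Large Strong approximation of controlled Markov chains with application to monotone schemes for Bellman equations}
\vskip15pt
Claude. Autonomous unpublished manuscript
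\end{center}

{\it Key words}: Bellman equation, monotone scheme, rate of convergence, strong approximation, Lindeberg method, innovation process, piecewise constant policies.\vskip5pt

{\it Mathematics Subject Classification} (2020): 65M15, 49L25, 93E20, 60F17.

\begin{center}{\bf Abstract}\end{center}

We bound the error of finite difference schemes of positive type for degenerate parabolic Bellman equations with Lipschitz data, without any assumption on the form or the spatial regularity of the weights. For mesh $h$ and time step $\tau$ the error is $O(h^{1/2}+\tau^{1/3})$, and the exponent $1/2$ is optimal. The previous bound in this generality was $O(h^{1/5}+\tau^{1/10})$. We also raise from $1/4$ to $1/3$ the order of approximation by piecewise constant policies.

\section{Introduction}

The value function $u$ of a control problem for a diffusion in $\R^d$ solves a Bellman equation
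\begin{equation}\label{hjb}
\partial_tu+\inf_{\alpha\in A}\{L^\alpha u-c^\alpha u+f^\alpha\}=0,\qquad u(T,\cdot)=g,
\end{equation}
where $L^\alpha$ is the generator of the diffusion under the constant control $\alpha$. The usual way to compute $u$ is to replace the diffusion by a controlled Markov chain on a grid with mesh $h$ and time step $\tau$ (Kushner and Dupuis (2001)). This gives a monotone scheme, whose solution $\bar u$ converges to $u$ (Barles and Souganidis (1991)). We are concerned with the rate of this convergence when the data are Lipschitz and the diffusion may degenerate. In that case $u$ is in general no better than Lipschitz.

The first rates are due to Krylov (1997, 2000). By shaking the coefficients and mollifying, he constructed smooth subsolutions of (\ref{hjb}) close to $u$. For the standard schemes they give
\begin{equation}\label{easy}
u-\bar u\le C(h^{1/2}+\tau^{1/4}).
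\end{equation}
The reverse inequality is harder, because mollification does not preserve supersolutions. It is known with the same exponents when the scheme has enough structure for the argument to be applied to $\bar u$ itself. This is so for semi-Lagrangian time discretizations (Barles and Jakobsen (2002); see also Debrabant and Jakobsen (2013) and Picarelli and Reisinger (2020)). It is also so for sums of second differences in fixed directions whose weights have Lipschitz square roots (Krylov (2005)). The latter condition may fail for the classical Kushner--Dupuis scheme.

For general schemes the best result we know is that of Barles and Jakobsen (2005, 2007). Using switching systems, they proved
\begin{equation}\label{hard}
\bar u-u\le C(h^{1/5}+\tau^{1/10}).
\end{equation}
Another route goes through controls which are constant on time intervals of length $\tau$. Krylov (1999) showed that this restriction changes the value by $O(\tau^{1/6})$. Jakobsen, Picarelli and Reisinger (2019) improved this to $O(\tau^{1/4})$, which is the limit of the usual mollification argument, and recovered the exponents of (\ref{hard}). To our knowledge it has remained open whether the gap between (\ref{easy}) and (\ref{hard}) is real.

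We show that it is not. Theorem \ref{main} gives a two-sided bound under moment conditions on the weights alone. It implies $|\bar u-u|\le C(h^{1/2}+\tau^{1/3})$ for finite difference schemes, and $C(h^{2/3}+\tau^{1/3})$ for symmetric schemes without drift. It also gives the order $1/3$ for piecewise constant policies.

To bound $\bar u-u$, one has to make the chain follow a given controlled diffusion. This is a strong approximation problem in which the coupling must not anticipate, and we adapt to it the method of Merlev\`ede and Rio (2012) for mixing sequences. They obtain each Gaussian increment from a block of the data by a quantile transformation conditional on the past. The increment is then exactly Gaussian and independent of the past, and the errors of successive blocks add in squares. Each error is estimated by the Lindeberg method, with test functions that depend on the past and are smoothed by an independent Gaussian variable.

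We make two changes. First, the transformation is applied at each instant to a noisy observation of the chain. It then amounts to subtracting a conditional mean, and the resulting Brownian motion is the innovation process of filtering theory (Wonham (1965), Fujisaki, Kallianpur and Kunita (1972)). Second, we condition on the past observations only, so that the chain stays hidden in a cloud around the diffusion. We control this cloud by a smoothed relative entropy. The dissipation of this entropy absorbs the Lindeberg errors, so that only their squares accumulate. Linear observations are used in a related way in the stochastic localization of Eldan (2013), applied to the central limit theorem by Eldan, Mikulincer and Zhai (2020). Entropy balances for linear filters are studied by Mitter and Newton (2005).

Section \ref{sec2} states the main result and Section \ref{sec3} its applications. The proofs are in Section \ref{sec4}, and the Appendix contains the analytic tools.

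\section{Definitions and main result}\label{sec2}

Vectors, matrices and tensors carry the Euclidean norm. Let $T>0$ and let $A$ be a separable metric space. The data are $\sigma^\alpha(t,x)\in\R^{d\times d'}$, $b^\alpha(t,x)\in\R^d$, $c^\alpha(t,x)\ge0$, $f^\alpha(t,x)\in\R$ and $g(x)\in\R$. We assume that they are continuous in $\alpha$ and that each of them, say $F$, satisfies
\begin{equation}\label{data}
|F|\le K,\qquad |F(t,x)-F(t',x')|\le K\big(|t-t'|^{1/2}+|x-x'|\big)
\end{equation}
for all $\alpha$. Put $a^\alpha=\sigma^\alpha(\sigma^\alpha)^\top$ and $L^\alpha=\frac12\tr(a^\alpha\nabla^2)+b^\alpha\cdot\nabla$.

Let $W$ be a standard Brownian motion in $\R^{d'}$. A control is an $A$-valued process $(\alpha_s)$ which is progressively measurable for the filtration of $W$. Given a control and a point $(t_0,x_0)$, let
\begin{equation}\label{sde}
dY_s=b_s\,ds+\sigma_s\,dW_s,\qquad Y_{t_0}=x_0,\qquad e_s=\exp\Big(-\int_{t_0}^sc_r\,dr\Big),
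\end{equation}
where $b_s=b^{\alpha_s}(s,Y_s)$, and similarly for $\sigma_s$, $c_s$ and $f_s$. The value function is
\begin{equation}\label{value}
u(t_0,x_0)=\inf_{(\alpha_s)}\E\Big(\int_{t_0}^Te_sf_s\,ds+e_Tg(Y_T)\Big).
\end{equation}
It is the bounded continuous viscosity solution of (\ref{hjb}).

\begin{Definition}\label{defscheme}
Let $G\subset[0,T]\times\R^d$ have finitely many points in each bounded set, and let $G^\circ=G\cap\{t<T\}$. A {\it scheme of positive type} attaches to each $z=(t,x)\in G^\circ$ a finite set of nonzero jumps $(\eta,\xi)$ with $z+(\eta,\xi)\in G$, and weights $q^\alpha_z(\eta,\xi)\ge0$ which are Borel functions of $\alpha$. We write
$$
\la F\ra=\sum_{(\eta,\xi)}F(\eta,\xi)\,q_z^\alpha(\eta,\xi),\qquad \Lambda^\alpha v(z)=\big\la v(t+\eta,x+\xi)-v(z)\big\ra .
$$
A {\it solution} is a bounded function $v$ on $G$ such that
\begin{equation}\label{scheme}
\inf_{\alpha\in A}\{\Lambda^\alpha v-c^\alpha v+f^\alpha\}=0\ \text{ on }G^\circ,\qquad v=g\ \text{ on }G\setminus G^\circ .
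\end{equation}
A {\it subsolution} is a bounded function for which the infimum is nonnegative on $G^\circ$ and $v\le g$ on $G\setminus G^\circ$. {\it Supersolutions} are defined by the reverse inequalities.
\end{Definition}

\begin{Definition}
Let $\eps\in\,]0,1]$. The scheme is {\it $\eps$-consistent} if, for all $z\in G^\circ$, $\alpha\in A$ and $k\in\R^d$,
\begin{align}
&\la\eta\ra=1,\quad\text{and }0\le\eta\le K\eps^3\text{ for every jump},\tag{C1}\\
&|\la\xi\ra-b^\alpha(z)|\le K\eps,\qquad|\la\xi\xi^\top\ra-a^\alpha(z)|\le K\eps^2,\tag{C2}\\
&|\la(k\cdot\xi)\,\xi\xi^\top\ra|+|\la(k\cdot\xi)\,\eta\ra|\le K\eps^2\big(|\sigma^\alpha(z)^\top k|+\eps|k|\big),\tag{C3}\\
&\la|\xi|^6\ra\le K\eps^6.\tag{C4}
\end{align}
\end{Definition}

Nothing else is assumed about the dependence of the weights on $z$. Throughout, $C$ denotes constants depending only on $K$, $T$, $d$ and $d'$.

\begin{Theorem}\label{main}
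Assume (\ref{data}). An $\eps$-consistent scheme of positive type has a unique solution $\bar u$, and
$$
\sup_G|\bar u-u|\le C\eps .
$$
More precisely:
\begin{enumerate}
\item Every subsolution $v$ with $|v|\le K(1+T)+1$ satisfies $v\le u+C\eps$.
\item There is a subsolution $v$ with $|v-u|\le C\eps$.
\end{enumerate}
\end{Theorem}

\begin{Remark}\label{remC3}
Up to a change of $K$, (C3) holds if $|\la\eta\xi\ra|\le C\eps^3$ and either $|\la\xi^{\otimes3}\ra|\le C\eps^3$ or $\la|\xi|^4\ra\le C\eps^4$. In the second case, use the Cauchy--Schwarz inequality and the bound $\la(k\cdot\xi)^2\ra\le|\sigma^\alpha(z)^\top k|^2+K\eps^2|k|^2$, which follows from (C2).
\end{Remark}

\begin{Remark}
The theorem concerns the whole space, and schemes which are infima of linear ones. It does not cover boundary conditions, Isaacs equations, or the abstract nonlinear schemes also allowed by Barles and Jakobsen (2007).
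\end{Remark}

\section{Application to finite differences and to piecewise constant policies}\label{sec3}

Let $h,\tau\in\,]0,1]$ with $T/\tau$ an integer. Let $\mathcal X\subset\R^d$ be locally finite, for instance $\mathcal X=h\mathbb Z^d$, and let $G=\{0,\tau,\dots,T\}\times\mathcal X$. For $z=(t,x)\in G^\circ$ consider
$$
L_{h}^\alpha\varphi(x)=\sum_{0<|\xi|\le Kh,\ x+\xi\in\mathcal X}m_z^\alpha(\xi)\big(\varphi(x+\xi)-\varphi(x)\big),
$$
where the weights $m_z^\alpha(\xi)\ge0$ are Borel in $\alpha$. Fix $\theta\in[0,1]$ and assume the stability condition $(1-\theta)\tau\sum_\xi m_z^\alpha(\xi)\le1$. The scheme is $\bar u(T,\cdot)=g$ and
\begin{multline}\label{fd}
\frac{\bar u(t+\tau,x)-\bar u(t,x)}{\tau}+\inf_{\alpha\in A}\Big\{L_h^\alpha\big[\theta\bar u(t,\cdot)+(1-\theta)\bar u(t+\tau,\cdot)\big](x)\\
-c^\alpha(z)\bar u(z)+f^\alpha(z)\Big\}=0 .
\end{multline}
It is explicit for $\theta=0$ and implicit for $\theta=1$.

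\begin{Theorem}\label{thmfd}
Assume (\ref{data}), and let $\gamma\in\{1/2,\,2/3\}$. Suppose that, for all $z$ and $\alpha$,
$$
\Big|\sum_\xi\xi\,m_z^\alpha(\xi)-b^\alpha(z)\Big|\le Kh^\gamma,\qquad
\Big|\sum_\xi\xi\xi^\top m_z^\alpha(\xi)-a^\alpha(z)\Big|\le Kh^{2\gamma}.
$$
If $\gamma=2/3$, suppose also that $|\sum_\xi\xi^{\otimes3}m_z^\alpha(\xi)|\le Kh^2$. Then the bounded solution of (\ref{fd}) satisfies
$$
\sup_G|\bar u-u|\le C(h^\gamma+\tau^{1/3}).
$$
\end{Theorem}

This follows directly from Theorem \ref{main}. Indeed (\ref{fd}) is (\ref{scheme}) with the weights
$$
q_z^\alpha(0,\xi)=\theta m_z^\alpha(\xi),\quad q_z^\alpha(\tau,\xi)=(1-\theta)m_z^\alpha(\xi),\quad q_z^\alpha(\tau,0)=\frac1\tau-(1-\theta)\sum_\xi m_z^\alpha(\xi).
$$
We have $\la\eta\ra=1$, $|\la\eta\xi\ra|\le C\tau$, $\la|\xi|^4\ra\le Ch^2$ and $\la|\xi|^6\ra\le Ch^4$. By Remark \ref{remC3}, the scheme is $\eps$-consistent for $\eps=h^\gamma\vee\tau^{1/3}$ and a larger $K$.

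For example, when $a=a^\alpha(z)$ is diagonally dominant, the Kushner--Dupuis weights on $h\mathbb Z^d$ are
$$
m(\pm h\mathbf e_i)=\frac{a_{ii}-\sum_{j\ne i}|a_{ij}|}{2h^2}+\frac{b_i^\pm}{h},
$$
$$
m\big(\pm h(\mathbf e_i+\mathbf e_j)\big)=\frac{a_{ij}^+}{2h^2},\qquad m\big(\pm h(\mathbf e_i-\mathbf e_j)\big)=\frac{a_{ij}^-}{2h^2}\qquad(i<j).
$$
Theorem \ref{thmfd} applies with $\gamma=1/2$, and with $\gamma=2/3$ if $b=0$. The same holds for the generalized finite differences of Bonnans and Zidani (2003) with stencils of bounded width.

\begin{Remark}
The exponent $\gamma=1/2$ cannot be improved, as is well known (see Dong and Krylov (2005)). Take $d=T=1$, $\sigma=c=f=0$, $b=1$ and $g(x)=|x|\wedge1$. Use the explicit upwind scheme with $h=1/n$ and $\tau=h^2$. Then $u(0,-1)=0$, while $\bar u(0,-1)=\E(|B/n-1|\wedge1)$ with $B$ binomial of parameters $n^2$ and $1/n$. Hence $\bar u(0,-1)\sim\sqrt{2h/\pi}$.
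\end{Remark}

Now let $u^\tau$ be defined by (\ref{value}), with the infimum restricted to controls which are constant on each interval $[j\tau,(j+1)\tau[$.

\begin{Theorem}\label{thmpc}
Assume (\ref{data}). Then $0\le u^\tau-u\le C\tau^{1/3}$ on $\{0,\tau,\dots,T\}\times\R^d$.
\end{Theorem}

We do not know whether the exponents $1/3$ in $\tau$ and $2/3$ in $h$ are optimal.

\section{Proofs}\label{sec4}

\subsection{Proof of Theorem \ref{main}}

By Lemma \ref{comp}, the solution $\bar u$ exists, is unique, is bounded by $K(1+T)$, and dominates every subsolution. So it is enough to prove Items 1 and 2.

We begin with the construction needed for Item 1. Since $u$ and $v$ are bounded by $C$, we may assume $\eps\le1/(12K+4)$. Fix $z_0=(t_0,x_0)\in G^\circ$ and a control $(\alpha_s)$, and let $Y$ be given by (\ref{sde}).

Let $M>|x_0|$, to be chosen large. Call $z=(t,x)\in G$ {\it active} if $t<T$ and $|x|\le M$. Let $E$ be the finite set made of the active points and of the endpoints of their jumps, and let $\cI$ be the set of inactive points of $E$. For $z\in E$ and $s\in[t_0,T]$, put
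$$
\omega_s(z)=\Big(1+\frac{s-t}{\eps}\Big)\vee\frac12\wedge\frac32\ \text{ if $z$ is active},\qquad\omega_s(z)=0\ \text{ if }z\in\cI,
$$
and let $\cG_sF(z)=\omega_s(z)\Lambda^{\alpha_s}F(z)$, which is $0$ on $\cI$. Thus $\cG_s$ generates a chain on $E$, which accelerates when its time coordinate $t$ lags behind $s$ and slows down when it is ahead. Its rates are bounded, by (C1) and (C2).

Define a random probability measure $\nu_s$ on $E$ by $\nu_{t_0}=\delta_{z_0}$ and, for every function $F$ on $E$,
\begin{equation}\label{filter}
d\nu_s(F)=\nu_s(\cG_sF)\,ds+\frac1{2\eps^2}\big(\nu_s(Fx)-\nu_s(F)\nu_s(x)\big)\cdot\sigma_s\,dW_s .
\end{equation}
Here and below, $t$ and $x$ denote the coordinate functions on $E$. This is the filtering equation for the chain observed through $\sigma_s^\top x/(2\eps^2)$ plus white noise, with $W$ as the innovation process. We shall only use the equation itself.

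Equation (\ref{filter}) is a finite system with locally Lipschitz coefficients, so it has a unique local solution. Its martingale part has the form $\nu_s(z)\kappa_s(z)\cdot dW_s$. Dividing $\nu_s(z)$ by the stochastic exponential of $\int\kappa_s(z)\cdot dW_s$ gives a linear ordinary differential system with nonnegative off-diagonal coefficients. Hence $\nu_s\ge0$. Moreover $\nu_s(1)-1$ solves a linear homogeneous equation started at $0$. So $\nu_s$ stays in the simplex and is defined on $[t_0,T]$.

Let $\psi(x)=(1+|x|^2)^{1/2}$. By (\ref{psi}), $\E\nu_s(\psi)\le\psi(x_0)+C$. We can therefore fix $M$ so large that
\begin{equation}\label{far}
\E\nu_s(|x|>M)\le\eps^2e^{-T/\eps^2}\qquad\text{for all }s\in[t_0,T].
\end{equation}

Item 1 rests on two lemmas. The first compares the two clocks, and the second is the strong approximation.

\begin{Lemma}\label{clock}
For $s\in[t_0,T]$,
$$
\E\nu_s\Big(\cosh\frac{t-s}{\eps^2}\Big)\le C\qquad\text{and}\qquad\E\nu_s(\cI)\le Ce^{-(T-s)/\eps^2}.
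$$
\end{Lemma}

\begin{Lemma}\label{track}
For $s\in[t_0,T]$, $\ \E\nu_s(|x-Y_s|^2)\le C\eps^2$.
\end{Lemma}

\noindent{\bf Proof of Lemma \ref{clock}.}
Let $\ell=(t-s)/\eps^2$ and $F=\cosh\ell$. We claim that, at every point of $E$ with $|x|\le M$,
\begin{equation}\label{lyap}
(\partial_s+\cG_s)F\le(C-F)/\eps .
\end{equation}
At an active point, (C1) gives $\eta/\eps^2\le1$ and $\la\eta^2\ra\le K\eps^3$. By Taylor's formula,
\begin{align*}
(\partial_s+\cG_s)F&\le\frac{\omega_s-1}{\eps^2}\sinh\ell+\frac{3K}\eps\cosh\ell\\
&=\frac1\eps\Big(3K\cosh\ell-\Big(|\ell|\wedge\frac1{2\eps}\Big)|\sinh\ell|\Big).
\end{align*}
If $|\ell|\ge6K+2$, the right side is at most $-F/\eps$, because $1/(2\eps)\ge6K+2$ and $|\sinh\ell|\ge F/2$. Otherwise $F\le C$. In both cases (\ref{lyap}) follows. At a point with $t=T$ we have $\ell\ge0$, and the left side of (\ref{lyap}) equals $-\eps^{-2}\sinh\ell\le(1-F)/\eps$. This proves the claim.

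Where $|x|>M$, we have $\cG_sF=0$ and $|\partial_sF|+F/\eps\le2\eps^{-2}e^{T/\eps^2}$. By (\ref{filter}), (\ref{far}) and (\ref{lyap}), the function $y(s)=\E\nu_s(F)$ satisfies $y'\le(C-y)/\eps$, with $y(t_0)=1$. This gives the first bound. The second follows from Markov's inequality on $\{t=T\}$, together with (\ref{far}). \hfill$\diamond$

\medskip\noindent{\bf Proof of Lemma \ref{track}.}
We measure space in units of $\eps$. Put
$$
X_z=x/\eps,\qquad y_s=Y_s/\eps,\qquad\Gamma=\sigma_s/\eps,\qquad\beta=b_s/\eps .
$$
Let $H_s=H(\nu_s,y_s)$ be the entropy of Notation \ref{nota}, and let $U_s=\nu_s(|X-y_s|^2)$. The pair $(\nu_s,y_s)$ satisfies (\ref{abstract}), so Lemma \ref{ito} gives the drift of $H_s$.

We check the assumptions of Proposition \ref{lind}. The scaled jumps are $\zeta=\xi/\eps$, with rates $\omega_s(z)q_z^{\alpha_s}$. Set
$$
\Gamma_z=\frac{\sqrt{\omega_s(z)}\,\sigma^{\alpha_s}(z)}{\eps},\qquad\beta_z=\frac{\omega_s(z)\,b^{\alpha_s}(z)}{\eps},\qquad
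\chi_s(z)=\frac{|t-s|}{\eps^2}+\frac{\one_\cI(z)}{\eps}.
$$
Then (\ref{mom}) follows from (C2)--(C4). At active points $|\omega_s-1|\le|t-s|/\eps$, and $|t-s|^{1/2}/\eps\le1+|t-s|/\eps^2$. Hence (\ref{data}) gives (\ref{lip}) at these points. At inactive points (\ref{lip}) holds because $|\Gamma|+|\beta|\le2K/\eps$.

By Lemma \ref{ito} and Proposition \ref{lind}, the drift of $H_s$ is at most
$$
C\big(1+U_s+\nu_s(\chi_s^{8/3})^{3/4}\big).
$$
The martingale part of $H_s$ is a true martingale, since $E$ is finite and $Y$ has moments of all orders. By Jensen's inequality and Lemma \ref{clock},
$$
\int_{t_0}^T\E\big(\nu_s(\chi_s^{8/3})^{3/4}\big)ds\le C\int_{t_0}^T\big(1+\eps^{-2}e^{-3(T-s)/(4\eps^2)}\big)ds\le C .
$$
Also $H_{t_0}\le0$, and $U_s\le12H_s+C$ by (\ref{coerc}). It follows that $\E U_s\le C+C\int_{t_0}^s\E U_r\,dr$. Gronwall's lemma gives $\E U_s\le C$, which is the claim. \hfill$\diamond$

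\medskip\noindent{\bf Proof of Item 1.}
On $G\setminus G^\circ$ there is nothing to prove, so consider the point $z_0$ fixed above. By (\ref{filter}),
$$
v(z_0)=\E\big(e_T\nu_T(v)\big)-\E\int_{t_0}^Te_s\,\nu_s(\cG_sv-c_sv)\,ds .
$$
Since $v$ is a subsolution, $\cG_sv\ge\omega_s(c^{\alpha_s}v-f^{\alpha_s})$ on $E$. With (\ref{data}) and the bound on $|v|$, this yields
$$
-(\cG_sv-c_sv)\le f_s+C\big(|x-Y_s|+|t-s|^{1/2}+|t-s|/\eps+\one_\cI\big).
$$
By (\ref{barrier}),
$$
v\le g(Y_T)+K|x-Y_T|+C\eps+C(T-t)/\eps .
$$
We insert these two bounds and use Lemmas \ref{clock} and \ref{track}. This gives
$$
v(z_0)\le\E\Big(\int_{t_0}^Te_sf_s\,ds+e_Tg(Y_T)\Big)+C\eps .
$$
The control was arbitrary, and Item 1 follows.

\medskip\noindent{\bf Proof of Item 2.}
Krylov's subsolution alone would require stronger consistency conditions than ours. We regularize it once more, exponentially. This creates a positive term which plays the part of the entropy dissipation in Lemma \ref{track}.

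Let $B$, $\rho_\eps$ and $w_0$ be as in Lemma \ref{krylov}. For $z\in[0,T]\times\R^d$ put
$$
w(z)=\eps\log\int e^{w_0(z')/\eps}\rho_\eps(z-z')\,dz',\qquad
\pi_z(z')=e^{(w_0(z')-w(z))/\eps}\rho_\eps(z-z').
$$
Thus $\pi_z$ is a probability density. By (\ref{w0}), $|w-u|\le C\eps$, and the exponential factor in $\pi_z$ lies between $1/C$ and $C$ on $z+B$.

Say that $\partial=\partial_t^i\nabla^j$ has order $n=2i+j$. Putting the derivatives on $\rho_\eps$ and using (\ref{rho}), we get
\begin{equation}\label{derw}
|\partial w|\le C\eps^{1-n}\quad(1\le n\le6),\qquad\int\frac{|\partial\pi_z|^2}{\pi_z}\,dz'\le C\eps^{-2n}\quad(1\le n\le4),
\end{equation}
where $\partial$ acts on $z$. Since $|\nabla w_0|\le C$, the second bound also holds for $\nabla_{x'}\partial_t\pi_z$, with $n=3$. Putting the derivatives on $w_0$ instead, we get
\begin{equation}\label{first}
\partial_tw(z)=\int\partial_tw_0\,\pi_z,\qquad\nabla w(z)=\int\nabla w_0\,\pi_z .
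\end{equation}

Fix $z\in G^\circ$ and $\alpha\in A$, and write $\sigma,a,c,f$ for the data at $(z,\alpha)$. Let $\varrho\ge0$ be the residual defined in (\ref{resid}), and set
$$
P(z')=\nabla w_0(z')-\nabla w(z),\qquad V=\int|\sigma^\top P|^2\pi_z,\qquad r=\int\varrho\,\pi_z .
$$
Note that $|P|\le C$. We have $\nabla^2w(z)=\int(\nabla^2w_0+\eps^{-1}PP^\top)\pi_z$. Hence
\begin{equation}\label{gain}
\partial_tw+L^\alpha w-cw+f\ge r+\frac V{2\eps}-C\eps\qquad\text{at }z .
\end{equation}
Moreover, by (\ref{first}) and because $\int\partial\pi_z=0$,
\begin{equation}\label{cent}
\partial\nabla w(z)=\int P\,\partial\pi_z\qquad\text{for $\partial$ of order at least }1 .
\end{equation}

We expand $w(t+\eta,x+\xi)-w(z)$ up to order $5$ and sum against the weights. Let $\kappa=(\eta^{1/2}+|\xi|)/\eps$, so that $\la\kappa^6\ra\le C$ by (C1) and (C4). By (\ref{derw}), a term of order $n$ is at most $C\eps\kappa^n$, and the remainder is at most $C\eps\kappa^6$. So the remainder contributes $O(\eps)$. There are four groups of terms.

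\smallskip
(a) By (C1) and (C2), the terms of orders $1$ and $2$ give $\partial_tw+L^\alpha w+O(\eps)$.

\smallskip
(b) By (\ref{cent}), the terms of order $3$ give
$$
\int\Big\la(\xi\cdot P)\Big(\eta\,\partial_t\pi_z+\frac16\,\xi^\top\nabla^2\pi_z\,\xi\Big)\Big\ra\,dz'.
$$
By (C3) and (\ref{derw}), this is $O(\sqrt V+\eps)$.

\smallskip
(c) Consider a term of order $4$ or $5$ which contains a space derivative. If $\kappa>1$, it is at most $C\eps\kappa^6$. If $\kappa\le1$, it is at most $C\kappa^3(\int(\xi\cdot P)^2\pi_z)^{1/2}$, by (\ref{cent}) and (\ref{derw}). By the Cauchy--Schwarz inequality and (C2), these terms contribute $O(\sqrt V+\eps)$.

\smallskip
(d) The last term is $\frac12\la\eta^2\ra\partial_t^2w$, with $\la\eta^2\ra\le K\eps^3$. By (\ref{first}), $\partial_t^2w=\int\partial_tw_0\,\partial_t\pi_z$. On $z+B$ we have
$$
\partial_tw_0=\varrho-\tfrac12\tr(a\nabla^2w_0)+O(1),\qquad0\le\varrho\le C/\eps .
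$$
Integration by parts gives
$$
\int\tr(a\nabla^2w_0)\,\partial_t\pi_z=-\int\sigma^\top P\cdot\sigma^\top\nabla_{x'}\partial_t\pi_z .
$$
Using (\ref{derw}) for each of the three pieces, we obtain $\eps^3|\partial_t^2w|\le C(\sqrt{\eps r}+\sqrt V+\eps)$.

\smallskip
Together with (\ref{gain}), these estimates show that
$$
\Lambda^\alpha w-cw+f\ge r+\frac V{2\eps}-C\big(\sqrt{\eps r}+\sqrt V+\eps\big)\ge-C\eps .
$$
Since $\Lambda^\alpha t=1$ and $c\ge0$, the function $v=w-C'\eps(1+T-t)$ is a subsolution for a large enough constant $C'$. This proves Item 2 and the theorem. \hfill$\diamond$

\subsection{Proof of Theorem \ref{thmpc}}

The lower bound is obvious. For the upper bound, keep the class of piecewise constant controls but replace $Y$ by its Euler scheme with step $\tau$. Replace also the cost by
$$
\sum_j\tau f_{j\tau}\prod_{i\le j}(1+\tau c_{i\tau})^{-1}+g(Y_T)\prod_i(1+\tau c_{i\tau})^{-1},
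$$
where the indices run over the time steps. Call $\tilde u$ the resulting value. The usual mean square estimates for the Euler scheme are uniform in the control. They show that $|\tilde u-u^\tau|\le C\tau^{1/2}$ and that $\tilde u$ is $C$-Lipschitz in $x$. Also $|\tilde u|\le K(1+T)$. By dynamic programming, for every $z=(t,x)$ with $t<T$ and every $\alpha$,
\begin{equation}\label{dpp}
(1+\tau c^\alpha(z))\,\tilde u(z)\le\tau f^\alpha(z)+\E\tilde u(t+\tau,x+\xi),\qquad\xi=\tau b^\alpha(z)+\sigma^\alpha(z)W_\tau .
\end{equation}
Uniformly in $z$ and $\alpha$,
$$
\E\xi=\tau b^\alpha(z),\qquad|\E\xi\xi^\top-\tau a^\alpha(z)|+|\E\xi^{\otimes3}|\le C\tau^2,\qquad\E|\xi|^6\le C\tau^3 .
$$

For $\kappa>0$, let $\xi^\kappa$ be $\xi$ rounded to the lattice $\kappa\mathbb Z^d$ if $|\xi|\le1/\kappa$, and $0$ otherwise. As $\kappa\to0$, $\xi^\kappa\to\xi$ in $\mathbb L^6$, uniformly in $z$ and $\alpha$. On $\{0,\tau,\dots,T\}\times(x_0+\kappa\mathbb Z^d)$, consider the scheme with weights $q_z^\alpha(\tau,\cdot)=\tau^{-1}\mathbb P(\xi^\kappa=\cdot)$. For small $\kappa$ it is $\tau^{1/3}$-consistent, with a constant $C$ in place of $K$. By (\ref{dpp}) and the Lipschitz property, $\tilde u-\delta_\kappa(T-t)$ is a subsolution, for some $\delta_\kappa\to0$. We apply Item 1 of Theorem \ref{main} and let $\kappa\to0$. This gives $\tilde u\le u+C\tau^{1/3}$ at the points $(j\tau,x_0)$, and $x_0$ is arbitrary. \hfill$\diamond$

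\section{Appendix}

We first record the standard maximum principle for the scheme. By (C2) and Taylor's formula, the function $\psi(x)=(1+|x|^2)^{1/2}$ satisfies
\begin{equation}\label{psi}
\Lambda^\alpha\psi\le|\la\xi\ra|+\tfrac12\la|\xi|^2\ra\le C_1 ,
\end{equation}
where $C_1$ depends only on $K$ and $d$.

\begin{Lemma}\label{comp}
For an $\eps$-consistent scheme, every subsolution lies below every supersolution. There is a unique solution, and it is bounded by $K(1+T)$. Every subsolution $v$ satisfies
\begin{equation}\label{barrier}
v(t,x)\le g(x)+C\eps+C(T-t)/\eps .
\end{equation}
\end{Lemma}

\noindent{\it Proof.}
Let $v$ be a subsolution and $v'$ a supersolution, and suppose that $\sup(v-v')>0$. For small $\kappa>0$, the function $v-v'-\kappa\psi-\kappa(C_1+1)(T-t)$ attains a positive maximum at some $z$. Then $z\in G^\circ$ and $v(z)>v'(z)$. By (\ref{psi}) and (C1), $\Lambda^\alpha(v-v')(z)\le-\kappa$ for every $\alpha$. Taking infima in (\ref{scheme}) gives $0\le-\kappa$, a contradiction.

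The functions $K(1+T-t)$ and $-K(1+T-t)$ are a supersolution and a subsolution. The supremum of all subsolutions is therefore bounded by $K(1+T)$, and it is a subsolution because the weights are nonnegative. If an inequality were strict at some point, one could raise the value at that point, since the weights there are bounded in $\alpha$. So this supremum is a solution.

Finally, let $g_\eps$ be a mollification of $g$ with $|g_\eps-g|\le K\eps$, $|\nabla g_\eps|\le K$ and $|\nabla^2g_\eps|\le C/\eps$. Then $g_\eps+K\eps+C'(T-t)/\eps$ is a supersolution for $C'$ large enough. This gives (\ref{barrier}). \hfill$\diamond$

\begin{Notation}\label{nota}
Let $(X_z)_{z\in E}$ be a finite family of points of $\R^d$, let $\nu$ be a probability on $E$, and let $y\in\R^d$. Under $\bE$, the point $z$ has law $\nu$, $X=X_z$, and $N$ is an independent standard Gaussian vector. We write $\bE_z$ for the conditional expectation given $z$, and $\|\cdot\|_r$ for the $\mathbb L^r$ norms under $\bE$. Let $p$ be the density of $Z=X+N$, and set
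\begin{gather*}
m=\bE X,\qquad U=\bE|X-y|^2,\qquad H(\nu,y)=\int p\log p+\frac U6,\\
S=-\nabla\log p(Z)=\bE(N\,|\,Z),\qquad D=\frac{Z-m}3-S,\\
\lambda(x)=\bE\log p(x+N),\qquad\varphi(x)=\lambda(x)+\frac{|x-y|^2}6 .
\end{gather*}
\end{Notation}

Up to an additive constant, $H$ is the relative entropy of $p$ with respect to the law $\mathcal N(y,3I)$. The relative entropy with respect to $\mathcal N(y,6I)$ is nonnegative, and $p\le1$. Hence
\begin{equation}\label{coerc}
\lambda\le0,\qquad-\bE\lambda(X)=-\int p\log p\le\frac U{12}+C,\qquad U\le12H+C .
\end{equation}
For $k\in\R^d$ let $\mathcal E_k=\exp(k\cdot N-|k|^2/2)$. Shifting $N$ by $k$ gives
\begin{equation}\label{shift}
\nabla\varphi(X+k)=\frac{m-y}3+\bE_z(D\,\mathcal E_k),\qquad\nabla\lambda(X+k)=-\bE_z(S\,\mathcal E_k).
\end{equation}
Differentiating at $k=0$, we get
\begin{equation}\label{hess}
\begin{gathered}
\nabla^2\varphi(X)=\bE_z(DN^\top),\\
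\nabla^3\varphi(X)[\zeta,\zeta,\zeta]=\bE_z\big((\zeta\cdot D)\,\zeta^\top(NN^\top-I)\zeta\big).
\end{gathered}
\end{equation}

For a Markov generator $\cG$ on $E$, we write $\cG\varphi$ for $\cG$ applied to $z\mapsto\varphi(X_z)$. Given a matrix $\Gamma$ and a vector $\beta$, put
$$
\cD=\bE|\Gamma^\top D|^2,\qquad\Delta=\bE\Big(\cG\varphi-\beta\cdot\nabla\varphi(X)-\frac12\tr\big(\Gamma\Gamma^\top\nabla^2\varphi(X)\big)\Big).
$$
Thus $\Delta$ is the Lindeberg error between the chain and the diffusion, for the test function $\varphi$.

\begin{Lemma}\label{ito}
Let $\cG$, $\Gamma$ and $\beta$ be bounded progressive processes. Suppose that $\nu_s$ is a probability on $E$ and that, for every $F$,
\begin{equation}\label{abstract}
d\nu_s(F)=\nu_s(\cG F)\,ds+\frac12\Cov_{\nu_s}(F,X)\cdot\Gamma\,dW_s,\qquad dy_s=\beta\,ds+\Gamma\,dW_s .
\end{equation}
Then $H(\nu_s,y_s)$ is an It\^o process with drift $\Delta-\frac38\cD$.
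\end{Lemma}

\noindent{\it Proof.}
Let $p_z$ be the density of $X_z+N$, so that $p=\sum_z\nu(z)p_z$. The first and second derivatives of $\int p\log p$ with respect to $\nu$ are
$$
\lambda(X_z)+1\qquad\text{and}\qquad\int\frac{p_zp_{z'}}p .
$$
They are bounded and continuous on the closed simplex, because $p\ge p_{z''}/|E|$ for some $z''$ and the ratios $p_{z'}/p_{z''}$ grow at most exponentially. So It\^o's formula applies: one may add a constant to all coordinates of $\nu$ and let it tend to $0$. The drift is
\begin{equation}\label{drift}
\bE\cG\varphi-\frac{\beta\cdot(m-y)}3+\frac{|\Gamma|^2}6-\frac16\bE|\Gamma^\top(X-m)|^2+\frac18\bE\big|\Gamma^\top\bE(X-m\,|\,Z)\big|^2 .
\end{equation}
The last three terms come from the quadratic variation of $y$, the covariation of $\nu$ and $y$, and the quadratic variation of $\nu$, in that order.

For random vectors write $(P,Q)=\bE(\Gamma^\top P\cdot\Gamma^\top Q)$. Since $\bE D=0$, (\ref{shift}) and (\ref{hess}) give
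$$
\bE\nabla\varphi(X)=\frac{m-y}3,\qquad\bE\tr\big(\Gamma\Gamma^\top\nabla^2\varphi(X)\big)=(D,N)=(D,S).
$$
From $Z-m=3(D+S)$ we obtain
\begin{gather*}
|\Gamma|^2=(N,Z-m)=3(S,D+S),\qquad\bE(X-m\,|\,Z)=3D+2S,\\
(X-m,X-m)=9(D+S,D+S)-|\Gamma|^2 .
\end{gather*}
Hence (\ref{drift}) equals
$$
\Delta+\frac12(D,S)+(S,D+S)-\frac32(D+S,D+S)+\frac18(3D+2S,3D+2S).
$$
The coefficients of $(S,S)$ and $(D,S)$ vanish, and that of $(D,D)$ is $-3/8$. \hfill$\diamond$

\medskip
In the next proposition, $[F]$ denotes the sum of $F(\zeta)$ over the jumps $\zeta=X_{z'}-X_z$ out of $z$, weighted by their rates under $\cG$.

\begin{Proposition}\label{lind}
Suppose that there are matrices $\Gamma_z$, vectors $\beta_z$, numbers $\chi(z)\ge0$ and a constant $K_1$ such that, for all $z\in E$ and $k\in\R^d$,
\begin{equation}\label{mom}
\begin{gathered}
\big|[\zeta]-\beta_z\big|+\big|[\zeta\zeta^\top]-\Gamma_z\Gamma_z^\top\big|+[|\zeta|^6]\le K_1,\\
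\big|[(k\cdot\zeta)\zeta\zeta^\top]\big|\le K_1\big(|\Gamma_z^\top k|+|k|\big),
\end{gathered}
\end{equation}
and
\begin{equation}\label{lip}
|\Gamma_z-\Gamma|+|\beta_z-\beta|\le K_1\big(1+|X_z-y|+\chi(z)\big).
\end{equation}
Then
$$
\Delta\le\frac38\cD+C\big(1+U+\|\chi^2\|_{4/3}\big),
$$
where $C$ depends only on $K_1$ and the dimensions.
\end{Proposition}

\noindent{\it Proof.}
Put $R^2=1+U+\|\chi^2\|_{4/3}$, $\delta=\Gamma_z-\Gamma$ and $\Theta=1+\bE_z|S|^2$. The moments of $|S|$ are bounded by those of $|N|$. Hence, by (\ref{lip}) and (\ref{shift}),
\begin{equation}\label{l2}
\|\delta\|_2+\|\beta_z-\beta\|_2+\|D\|_2+\|\nabla\varphi(X)\|_2\le CR,\qquad\|\Theta\|_4\le C .
\end{equation}
The second formula in (\ref{shift}) gives $|\nabla^j\lambda(X)|\le C\Theta$ for $j=1,2,3$, and so $|\nabla^2\varphi(X)|\le C\Theta$. Since $|S|^2\le\bE(|N|^2\,|\,Z)$,
$$
\bE\big(|X-y|^2|S|^2\big)\le2\bE\big(|Z-y|^2|N|^2\big)+2\bE\big(|N|^2|S|^2\big)\le C(1+U).
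$$
With (\ref{lip}) and H\"older's inequality, this yields
\begin{equation}\label{weight}
\bE\big((1+|\delta|^2)\Theta\big)\le CR^2 .
\end{equation}
We now expand $\cG\varphi=[\varphi(X+\zeta)-\varphi(X)]$ to the third order.

\smallskip
{\it First order.} By (\ref{mom}) and (\ref{l2}), $\bE|([\zeta]-\beta)\cdot\nabla\varphi(X)|\le CR^2$.

\smallskip
{\it Second order.} We have $\Gamma_z\Gamma_z^\top-\Gamma\Gamma^\top=\Gamma\delta^\top+\delta\Gamma^\top+\delta\delta^\top$. By (\ref{hess}) and the symmetry of $\nabla^2\varphi$,
$$
\frac12\tr\Big(\big([\zeta\zeta^\top]-\Gamma\Gamma^\top\big)\nabla^2\varphi(X)\Big)=\bE_z\big(\Gamma^\top D\cdot\delta^\top N\big)+O\big((1+|\delta|^2)\Theta\big).
$$
By (\ref{l2}) and (\ref{weight}), the expectation of this is at most $CR\sqrt\cD+CR^2$.

\smallskip
{\it Third order.} Let $\Psi=\big(\bE_z(|\Gamma_z^\top D|^2+|D|^2)\big)^{1/2}$. Then
$$
\Psi\le\big(\bE_z|\Gamma^\top D|^2\big)^{1/2}+(1+|\delta|)\big(\bE_z|D|^2\big)^{1/2},
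$$
so that $\bE\Psi\le\sqrt\cD+CR^2$. By (\ref{hess}) and the second line of (\ref{mom}), applied with $k=D$, the sum of the third order terms is at most $C\Psi$.

\smallskip
{\it Remainder for $|\zeta|\le1$.} By (\ref{shift}), the remainder equals $\int_0^1\bE_z\big((\zeta\cdot D)\,\mathcal R_{\theta\zeta}\big)d\theta$, where
$$
\mathcal R_k=\mathcal E_k-1-k\cdot N-\frac{(k\cdot N)^2-|k|^2}2 .
$$
By the orthogonality of the Hermite polynomials, $\bE\mathcal R_k^2=\sum_{j\ge3}|k|^{2j}/j!\le|k|^6$ for $|k|\le1$. So the remainder is at most $|\zeta|^3(\bE_z(\zeta\cdot D)^2)^{1/2}$. By the Cauchy--Schwarz inequality and (\ref{mom}), the sum over these jumps is at most
$$
[|\zeta|^6]^{1/2}\big(\bE_z(D^\top[\zeta\zeta^\top]D)\big)^{1/2}\le C\Psi .
$$

\smallskip
{\it Remainder for $|\zeta|>1$.} The remainder is the same for $\varphi$ and for $\lambda$. Since $\lambda\le0$, it is bounded above by $|\zeta|^6(-\lambda(X)+C\Theta)$. By (\ref{mom}) and (\ref{coerc}), these jumps contribute at most $C(1+U)$ to $\Delta$.

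\smallskip
Altogether $\Delta\le CR\sqrt\cD+CR^2\le\frac38\cD+C'R^2$. \hfill$\diamond$

\medskip
The last lemma is the method of shaking the coefficients of Krylov (1997, 2000). We recall the construction in the form used above. Let $B=[-\eps^2,\eps^2]\times\{|x|\le\eps\}$. Fix a smooth probability density $\rho=\rho_0^{10}$, where $\rho_0\ge0$ is smooth and supported in $[-1,1]\times\{|x|\le1\}$. Then
\begin{equation}\label{rho}
|\partial_t^i\nabla^j\rho|\le C\rho^{1/2}\qquad\text{for }i+j\le5 .
\end{equation}
Put $\rho_\eps(t,x)=\eps^{-d-2}\rho(t/\eps^2,x/\eps)$.

\begin{Lemma}\label{krylov}
There is a smooth function $w_0$ on $\{t<T+2\eps^2\}$ with the following properties. For all $z\in[0,T]\times\R^d$, $z'\in z+B$ and $\alpha\in A$,
\begin{equation}\label{w0}
|w_0(z')-u(z)|\le C\eps,\quad|\nabla w_0(z')|\le C,\quad|\partial_tw_0(z')|+|\nabla^2w_0(z')|\le C/\eps,
\end{equation}
and
\begin{multline}\label{resid}
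\varrho(z'):=\partial_tw_0(z')+\tfrac12\tr\big(a^\alpha(z)\nabla^2w_0(z')\big)+b^\alpha(z)\cdot\nabla w_0(z')\\
-c^\alpha(z)w_0(z')+f^\alpha(z)\ge0 .
\end{multline}
\end{Lemma}

\noindent{\it Proof.}
Extend the data to all $t\in\R$, keeping them constant in $t$ on each side of $[0,T]$. Let $u^\eps$ be the value function of the problem with horizon $T+3\eps^2$ and terminal cost $g$, in which the controls are pairs $(\alpha,k)\in A\times(B+B)$ and the data at $z$ are the original data at $z-k$. We use the standard stability estimates for stochastic equations and the dynamic programming principle (Krylov (1980), Chapters 2 and 3). They show that, for $t\ge-2\eps^2$, $u^\eps$ satisfies (\ref{data}) with a constant $C$, and that $|u^\eps-u|\le C\eps$ on $[0,T]\times\R^d$. Hence $w_0=\rho_\eps*u^\eps$ satisfies (\ref{w0}).

Let $Y$ start from $z=(t,x)$ with the constant control $\alpha$. For $k\in B+B$, the process $(s,Y_s)+k$ is a trajectory of the new problem with the constant control $(\alpha,k)$. By dynamic programming, for $t\le s\le t+\eps^2$,
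$$
u^\eps(z+k)\le\E\Big(\int_t^se_rf_r\,dr+e_s\,u^\eps\big((s,Y_s)+k\big)\Big).
$$
Take $k=z'-z-k'$ and integrate against $\rho_\eps(k')\,dk'$. The same inequality then holds with $w_0$ in place of $u^\eps$ and with $k=z'-z$. Applying It\^o's formula, dividing by $s-t$ and letting $s\downarrow t$ gives (\ref{resid}). \hfill$\diamond$

\end{document}
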